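\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage[margin=2.7cm]{geometry}
\usepackage{hyperref}

\title[Entropy and classification of free quantum group factors]{Entropy and classification of free orthogonal quantum group factors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\re}{Re}
\newcommand{\Cz}{\mathbb C}
\newcommand{\cO}{\mathcal O}
\newcommand{\cN}{\mathcal N}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\sa}{\mathsf a}
\newcommand{\sbb}{\mathsf b}
\newcommand{\scc}{\mathsf c}
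\newcommand{\sd}{\mathsf d}
\newcommand{\sg}{\mathsf g}
\newcommand{\sh}{\mathsf h}
\newcommand{\sU}{\mathsf U}
\newcommand{\sD}{\mathsf D}
\newcommand{\sW}{\mathsf W}
\newcommand{\sV}{\mathsf V}

\begin{document}

\begin{abstract}
We prove that the $1$-bounded entropy of the von Neumann algebra of the free orthogonal quantum group $A_o(n)$ is $n^2/4+o(n)$. It follows that, for every sufficiently large $n$, this factor is not isomorphic to the factor of any other $A_o(m)$. The proof counts microstates. We compute the volume of the approximate solutions of the defining relations, and we show that these approximate solutions lie close to true microstates.
\end{abstract}

\maketitle

\section{Introduction and main results}

For $n\geq 2$, Wang's \emph{free orthogonal quantum group} $A_o(n)$ is the universal unital $*$-algebra generated by the entries of an $n\times n$ unitary matrix $u=(u_{ij})$ subject to $u_{ij}=u_{ij}^*$, see \cite{Wa}. Its Haar state $\mu_0$ is a trace. For $n\geq3$ the associated von Neumann algebra $A_o(n)''$ is a $II_1$ factor \cite{VV}.

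Collins, H\"artel and Thom \cite{CHT} found a self-dual free resolution of the counit of $A_o(n)$. Combining it with a theorem of Vergnioux \cite{Ve2}, they showed that every $\ell^2$ Betti number is zero. They asked whether the generators have microstates, and whether $A_o(n)''$ is an interpolated free group factor. Microstates were constructed for $n\geq4$ in \cite{BCV}. Brannan and Vergnioux \cite{BV} answered the second question negatively, by proving that $A_o(n)''$ is strongly $1$-bounded in the sense of Jung \cite{Ju1}.

This leaves the isomorphism problem: do the factors $A_o(n)''$ remember $n$? The $\ell^2$ Betti numbers do not, and according to the recent preprint \cite{OAI} the free group factors do not remember their rank. We solve the problem for large $n$ by means of the $1$-bounded entropy $h$ of Hayes \cite{Ha}. This is an invariant of tracial von Neumann algebras, and it is $<\infty$ exactly for the strongly $1$-bounded ones \cite[Theorem A.9 and Proposition A.16]{Ha}. We determine it asymptotically.

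\begin{theorem}\label{main}
As $n\to\infty$,
\[h(A_o(n)'')=\frac{n^2}{4}+o(n).\]
\end{theorem}

The error is smaller than the gap between consecutive values of $n^2/4$, and this gives the classification.

\begin{theorem}\label{class}
There is an $n_0$ with the following property. If $n\geq n_0$, $m\geq2$ and $A_o(n)''\cong A_o(m)''$, then $m=n$. The same holds for the reduced $C^*$-algebras.
\end{theorem}

Indeed, by Theorem \ref{main} the sequence $h(A_o(n)'')$ is eventually strictly increasing and unbounded. None of its terms is $+\infty$, by \cite{BV} for $n\geq3$ and by amenability for $n=2$. The statement on $C^*$-algebras follows because their trace is unique for $n\geq 3$ \cite{VV}. We have not made $n_0$ explicit, and we do not separate the finitely many factors with $n<n_0$ from each other.

The proof of Theorem \ref{main} has three ingredients. They concern unitaries $U\in M_n(M_N(\Cz))$ whose entries are self-adjoint up to an error $\delta$, and whose law is invariant under the quantum group (section \ref{inv}). First, we show that these unitaries have Haar measure about $\delta^{n^2N^2}$ (section \ref{vol}). Second, if $\delta$ is small, each of them is close to a microstate of $\mu_0$ (section \ref{stab}). Third, the ones close to a given microstate have measure about $(e^{-1/4}\delta)^{n^2N^2}$ (section \ref{ent}). The quotient of the two volumes counts the microstates.

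All three steps rest on the linearization $1+\Theta$ of the relations, which corresponds to the middle differential of the resolution in \cite{CHT}. For the Haar state, $\Theta$ is a version of Vergnioux's edge reversing operator \cite{Ve1}, whose shift structure was exploited in \cite{BV}. We show that enough of this structure survives for approximate solutions. Several general ideas are borrowed. Deriving Schwinger--Dyson equations from the maximality of an entropy goes back to Voiculescu; see \cite{JLS} for a recent account. Descending an energy along negative directions of its Hessian is inspired by Subag \cite{Su}. The covering argument of section \ref{ent} follows Jung \cite{Ju2}; see also \cite{Sh,HJK}.

Throughout, $n$ is large and $q\in(0,1)$ is defined by $q+q^{-1}=n$. The letter $C$ and the symbol $O(\cdot)$ refer to absolute constants, except in Taylor expansions in a parameter $s\to0$.

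\section{Invariant laws and approximate representations}\label{inv}

Let $(B,\tau)$ be a tracial von Neumann algebra. For matrices over $B$ we write $y^t$ for the transpose, $\bar y=(y^t)^*$, $\Tr y=\sum_I\tau(y_{II})$ and $(y\otimes z)_{Ii,Jj}=y_{IJ}z_{ij}$. On $M_n(B)$ we use $\tr=\Tr/n$, the inner product $\la y,z\ra=\tr(y^*z)$ and its norm $\|\cdot\|_2$. Note that $\|y^t\|_2=\|y\|_2$ and $\|y^t\|\leq n\|y\|$. For a unitary $U\in M_n(B)$ we put
\begin{gather*}
D=U-\bar U,\qquad \delta=\|D\|_2,\qquad f=\re\tr(U^tU)=1-\delta^2/2,\\
W=\re(U^*D),\qquad W'=\re(DU^*),\qquad \Theta\xi=U\xi^tU .
\end{gather*}
The operator $\Theta$ is unitary and $\Theta^{-1}\xi=\overline{U\xi^*U}$. Since $D_{ij}^*=-D_{ij}$ and $U$ is unitary,
\begin{equation}\label{x}
x:=\frac1n\sum_{i,j}D_{ij}D_{ij}^*=\frac2n\sum_iW_{ii}=\frac2n\sum_iW'_{ii},\qquad 0\leq x\leq4 .
\end{equation}

The \emph{law} of $U$ is the joint $*$-distribution of its entries. For an open set $\cO$ of laws, let $\Gamma_N(\cO)$ be the set of unitaries in $M_n(M_N(\Cz))$ with law in $\cO$. From now on $m=nN$. A statement holds for \emph{good microstates} of a law if it holds on $\Gamma_N(\cO)$ for some neighbourhood $\cO$ of that law and all large $N$. The group $U(N)$ acts by conjugating the entries. Let $K_\eps$ be the least size of a subset of $\Gamma_N(\cO)$ that is $\eps$-dense for the $\|\cdot\|_2$-distance between orbits. Then
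\[h(A_o(n)'')=\sup_{\eps>0}h_\eps,\qquad h_\eps=\inf_{\cO\ni\mu_0}\limsup_{N\to\infty}N^{-2}\log K_\eps .\]
This is the definition in \cite[Section 2]{HJK}: polar decomposition in one direction, and taking real parts of the entries in the other, pass between self-adjoint and unitary microstates with vanishing error.

We recall the representation theory from \cite{Ba}. The intertwiners between tensor powers of $u$ have the non-crossing pairings as a basis. The irreducible corepresentations live on the ranges $H_k\subset(\Cz^n)^{\otimes k}$ of the Jones--Wenzl projections $p_k$. These are real and unchanged by reversing the order of the legs. The dimensions $d_k$ satisfy $nd_k=d_{k+1}+d_{k-1}$ and $d_{k-1}d_{k+1}=d_k^2-1$, and $d_{k-1}/d_k$ increases to $q$. The partial trace of $p_k$ over its first or last leg is $(d_k/d_{k-1})p_{k-1}$. The decomposition $H_k\otimes\Cz^n=H_{k+1}\oplus H_{k-1}$ is given by real isometries $T_k^l\colon H_l\to H_k\otimes\Cz^n$, $l=k\pm1$. Here $T_k^{k+1}$ is the inclusion, and
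\begin{equation}\label{frob}
(T_l^k)_{Ja,I}=\sqrt{d_k/d_l}\;(T_k^l)_{Ia,J}.
\end{equation}

Let $u,u'$ be two commuting copies of the fundamental matrix, commuting with $B$. The joint law of a family of matrices $Y\in M_n(B)$ is \emph{invariant} if it is preserved by the coaction $Y\mapsto uYu'$. This is a closed condition. An invariant law of a unitary with $\delta=0$ is $\mu_0$, by uniqueness of the Haar state. Suppose that $B$ is generated by such a family. An $n^l\times n^k$ matrix $y$ over $B$ is \emph{covariant} if the coaction sends it to $u^{\otimes l}yu'^{\otimes k}$. Covariance is preserved by $y\otimes z$, by $y_1y_2^*y_3$, by composition with intertwiners, and by $y\mapsto\bar y$ in $M_n(B)$.

The isotypic components of $L^2(B)$ for the two coactions are labelled by the \emph{row spin} and the \emph{column spin}. Different spins are orthogonal. If $y=p_lyp_k$ and $y'=p_ly'p_k$ are covariant, then Schur orthogonality reads
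\begin{equation}\label{schur}
\tau(y_{IJ}^*y'_{I'J'})=(p_l)_{II'}(p_k)_{JJ'}\Tr(y^*y')/(d_ld_k).
\end{equation}

We write $S$ for an $n\times n$ matrix of free circular elements of variance $1/n$, free from $B$, and $E$ for the expectation onto $B$. Adjoining $S$ to an invariant family keeps it invariant. Let the entries of $\xi$ be linear combinations of elements $bS_{ij}b'$ with $b,b'\in B$, and put $A=U^*\xi-\xi^*U$. The bilinear form $\tr(y^tz)$ is symmetric, and terms with unequal numbers of factors $S_{ij}$ and $S_{ij}^*$ have trace zero. Hence
\begin{equation}\label{hess}
f(Ue^{sA})=f-s^2Q(\xi)+O(s^3),\qquad Q(\xi)=\|\xi+\Theta\xi\|_2^2-\la\xi,\xi W+W'\xi\ra .
\end{equation}

Our basic tool is a substitute for the irreducible corepresentations when $U$ is only an approximate solution.

\begin{lemma}\label{words}
Let $U$ be a covariant unitary. There are covariant matrices $w_k$, unitary on $H_k$, with $w_0=1$ and $w_1=U$, such that the numbers $\gamma_k^l=d_l^{-1}\Tr(w_l^*\,T_k^{l*}(w_k\otimes U)T_k^l)$ satisfy
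\[1-2q^2\delta^2\leq\gamma_k^{k+1}\leq1,\qquad|\gamma_k^{k-1}-\tr(U^tU)|\leq3q\delta^2 .\]
There are also covariant unitaries $v_k$ with the same properties for $U\otimes v_k$.
\end{lemma}

\begin{proof}
Let $\Omega_{\pm\pm}$ be the four blocks of the unitary $\Omega=w_k\otimes U$ on $H_{k+1}\oplus H_{k-1}$. Take one copy of this space as source and one as range. Consider the finite von Neumann algebra generated by the four summand projections, $\Omega$ and $w_{k-1}$. By cancellation, the two copies of $H_{k+1}$ are equivalent in it. So the polar part of $\Omega_{++}$ extends to a unitary $w_{k+1}$ in this algebra. By Kaplansky's theorem, $w_{k+1}$ is a bounded $L^2$-limit of \emph{alternating polynomials}. By this we mean linear combinations of composable products $y_1y_2^*y_3\cdots y_{2j+1}$, where each $y_i$ is a block of $\Omega$ or is $w_{k-1}$. In particular $w_{k+1}$ is covariant.

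We have $|\Omega_{++}|^2=1-\Omega_{-+}^*\Omega_{-+}$ and $|\Omega_{--}^*|^2=1-\Omega_{-+}\Omega_{-+}^*$. Therefore
\[d_{k+1}(1-\gamma_k^{k+1})=d_{k-1}-\Tr|\Omega_{--}|\leq d_{k-1}(1-\re\gamma_k^{k-1}).\]
For the inner product $d_k^{-1}\Tr(y^*z)$, the map $\iota(Y)=(w_{k-1}\otimes Y)p_k$ is an isometry on $M_n(B)$. We have $\gamma_{k-1}^k=\la\iota(U),w_k\ra$, and \eqref{frob} gives $\gamma_k^{k-1}=\la\iota(\bar U),w_k\ra$. Put $\eps_k=(2-2\gamma_k^{k+1})^{1/2}$, so that $\eps_0=0$ and $\|w_k-\iota(U)\|=\eps_{k-1}$. The displayed inequality gives
\[\eps_k\leq q\|w_k-\iota(\bar U)\|\leq q(\eps_{k-1}+\delta),\]
whence $\eps_k\leq2q\delta$. Also $|\gamma_k^{k-1}-\la\bar U,U\ra|\leq\eps_{k-1}^2/2+\delta\eps_{k-1}\leq3q\delta^2$. To get $v_k$, run the construction for $U^*$, take adjoints and reverse the legs.
\end{proof}

\section{The volume of the approximate solutions}\label{vol}

For a law $\mu$, let $\chi(\mu)=\inf_{\cO\ni\mu}\limsup_Nm^{-2}\log{\rm Haar}(\Gamma_N(\cO))$. In this section we prove the following.

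\begin{proposition}\label{volume}
\begin{enumerate}
\item If $n^{-21}\leq R\leq n^{-19}$, every invariant law with $\delta\leq R$ has $\chi\leq\log R+o(1/n)$.
\item There is an invariant law with $\delta\sim n^{-200}$ and $\chi\geq\log\delta-o(1/n)$.
\end{enumerate}
\end{proposition}

The function $\chi$ is upper semicontinuous. So for $\beta\geq0$ the function $\chi+\beta f$ attains a maximum $\Psi(\beta)$ on the invariant laws. The limit law of a Haar distributed unitary is that of the polar part of $S$, which is invariant. Hence $\Psi(0)=0$. The function $\Psi$ is convex, and the value of $f$ at any maximizer is a subgradient. We fix $\beta>0$ and a unitary $U$ whose law $\mu$ is a maximizer, and we estimate $f$.

Let $Y$ be a matrix of polynomials in the entries of $U,S$ and their adjoints. Let $\partial Y$ be the linear function of $Z$ given by the Leibniz rule and $U\mapsto UZ$, $U^*\mapsto-ZU^*$, with $S$ constant. If $Y$ is $n\times n$, we view $\partial Y$, like $\Theta$ and $\ad Y$, as an element of $\cN={\rm End}(M_n)\otimes\tilde B\otimes\tilde B^{\rm op}$. Here $\tilde B$ is generated by $B$ and $S$. We write $\tr_\cN$ for the tracial state of $\cN$.

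\begin{lemma}\label{vary}
Let $\xi$ be a covariant polynomial, $A=U^*\xi-\xi^*U$ and $L=\partial A$. If $\xi$ does not involve $S$, then
\begin{equation}\label{first}
\tr_\cN L+\beta\la\Theta^{-1}U-\Theta U,UA\ra=0.
\end{equation}
If $\xi$ is linear in $S$, and $J(\xi)=\frac12\tr_\cN((\ad A-L)L)$, then
\begin{equation}\label{second}
\beta Q(\xi)\geq J(\xi)+\frac{|\la\Theta S+fS,\xi\ra|^2}{1-f^2}.
\end{equation}
\end{lemma}

\begin{proof}
Substitute matrices of size $m$, with $S$ and $S^t$ of norm at most $3$. For $s$ small, independently of $N$, the map $U\mapsto U_s=Ue^{sA}$ is injective, because $A$ is uniformly Lipschitz for $\|\cdot\|_2$. Up to an isometry its differential is $1+sL+\frac{s^2}2(\ad A)L+O(s^3)$. So $m^{-2}$ times its log-Jacobian is $s\tr_\cN L+s^2J+O(s^3)$.

The law of $U_s$ is invariant, and the derivative of $f(U_s)$ at $0$ is $\la\Theta^{-1}U-\Theta U,UA\ra$. Maximality gives \eqref{first}.

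For \eqref{second}, let $U$ range over good microstates of $\mu$ and let $S$ be a Ginibre matrix. With probability at least $1/2$, the law of $(U,S)$ is as close as we like to the free joint law \cite{Vo}. In that law $\tr_\cN L=0$. Also, $b_s=\bar U_s-fU_s$ satisfies
\[\la S,b_s\ra=-s\la\Theta S+fS,\xi\ra+O(s^2),\qquad\|b_s\|_2^2=1-f^2+O(s).\]
For a fixed value of $U_s$, the event $|\la S,b_s\ra|^2\geq t\|b_s\|_2^2$ has Gaussian probability $e^{-m^2t}$. Apply Fubini's theorem to the set of pairs $(U_s,S)$ so obtained. It shows that $\chi$ increases by at least $s^2$ times the right side of \eqref{second}, up to $o(s^2)$. Now use \eqref{hess} and maximality. For $\xi=\Theta S$ the same argument excludes $f=\pm1$.
\end{proof}

As a first application, take $\xi=US^tD$. Then $Q(\xi)\leq4\delta^2-\tr(WD^*D)$. Also $\|L\|\leq C$ and $\|A\|_2\leq C$, so $J(\xi)\geq-C$. Thus
\begin{equation}\label{cubic}
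\tr(WD^*D)\leq4\delta^2+C/\beta .
\end{equation}

We now construct vectors on which $\Theta$ is almost a shift. For $n^k\times n^k$ matrices $y,z$ over $B$, put
\[\{y,z\}_{i_0j_0}=\sum y_{i_0\dots i_{k-1},\,j_1\dots j_k}\;S_{i_kj_k}\;z_{i_k\dots i_1,\,j_{k-1}\dots j_0}.\]
This is covariant if $y$ and $z$ are, and $\Theta\{y,z\}=\{U\otimes y,z\otimes U\}$. For $k\geq1$ define
\[e_k=(U\otimes v_{k-1})p_k,\qquad\xi_k=\frac{nd_{k-1}}{d_k}\{e_k,w_k\}.\]
In particular $\xi_1=\Theta S$.

\begin{lemma}\label{wave}
\begin{enumerate}
\item $E(\xi_k^*\xi_k)=1$, and $E(\xi_l^*\xi_k)=E(\xi_k\xi_l^*)=0$ for $l\neq k$.
\item $\la\xi_l,\Theta\xi_k\ra=0$ for $l\neq k+1$, and $1-d_k^{-2}-4q^2\delta^2\leq\la\xi_{k+1},\Theta\xi_k\ra\leq1$.
\item $\la\xi_k,W'\xi_k\ra\geq1-f-Cq^2(\delta^2+1/\beta)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use $E(S_{ij}^*bS_{i'j'})=E(S_{ij}bS_{i'j'}^*)=\delta_{ii'}\delta_{jj'}\tau(b)/n$. The entries of $e_k$ and of $w_k$ have column spin $k$, which gives the vanishing in (1). For the vanishing in (2), note that $\sum_j\tau((w_k\otimes U)_{I,Jj}(w_l)_{I',J'j}^*)$ is an invariant tensor in $(J,J')\in H_k\otimes H_{l-1}$.

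Let $y,y'$ be covariant of size $n^k$ with $y=(1\otimes p_{k-1})yp_k$, and let $z=p_kzp_k$. By invariance,
\[\sum_i\tau(y_{iI,J}^*y'_{iI',J'})=(p_{k-1})_{II'}(p_k)_{JJ'}\frac{\Tr(y^*y')}{d_{k-1}d_k}.\]
Writing $\Tr_{k-1}$ for the partial trace over the first $k-1$ legs, we obtain
\begin{equation}\label{wick}
E(\{y,z\}^*\{y',z'\})=\frac{\Tr(y^*y')}{nd_{k-1}^2}\,\Tr_{k-1}(z^*z').
\end{equation}
This proves (1). Since $\Tr(e_{k+1}^*(U\otimes e_k))=(d_{k+1}/d_k)\Tr(v_k^*e_k)$, it also gives
\[\la\xi_{k+1},\Theta\xi_k\ra=(1-d_k^{-2})\,\gamma_{k-1}^k(v)\,\gamma_k^{k+1}(w),\]
which proves (2).

For $k=1$, the left side of (3) is $\tr W=1-f$. For $k\geq2$ put $v=v_{k-1}$. By \eqref{wick}, \eqref{frob} and $\Cz^n\otimes H_{k-1}=H_k\oplus H_{k-2}$,
\[\la\xi_k,W'\xi_k\ra=\frac{nd_{k-1}}{d_k}\tr W-\frac{d_{k-2}}{d_k}\,G,\qquad G=\frac1{d_{k-1}}\sum\tau(v_{I,aJ}^*W_{ab}v_{I,bJ}).\]
Replace $v$ by $p_{k-1}(U\otimes v_{k-2})$, which is at normalized distance at most $2q\delta$. This changes $G$ by at most $4q\delta\|WU^t\|_2+4q^2\delta^2\|W\|\leq C\delta^2$. The new value is $\la U^t,WU^t\ra=\tr(W-2W^2+WD^*D)$. Now (3) follows from \eqref{cubic}.
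\end{proof}

The $w_k$ are not smooth functions of $U$. The next lemma shows that this does not matter, because almost all terms of $J$ vanish for reasons of spin.

\begin{lemma}\label{jac}
Let $\xi=\sum_{k\geq1}a_k\xi_k$, with $a_k$ real and $\sum a_k^2=1$. Then
\[\beta Q(\xi)\geq-1+\frac{a_1^2}{1-f^2}.\]
\end{lemma}

\begin{proof}
We may assume that the sum is finite. Substitute the alternating polynomials from the proof of Lemma \ref{words} into one another, starting with the largest $k$. This approximates $w_k$ and $v_k$ in $L^2$ by covariant polynomials supported on $H_k$, which we denote by the same letters. By Lemma \ref{wave}, $\la\Theta S+fS,\xi\ra$ tends to $a_1$. So by \eqref{second} it suffices to show that $J(\xi)\geq-1$ in the limit.

Expand $w_k$ into products of scalar intertwiners, letters $1^{\otimes i}\otimes U\otimes1^{\otimes j}$ and their adjoints. Here $i\leq k-1$, with equality only for the last letter of $\Omega=w_{k-1}\otimes U$. For the column coaction, such a letter intertwines $u^{\otimes(i+1)}\otimes1$ with $u^{\otimes i}\otimes1$. Hence $\partial w_k(Z)$ is a sum of terms $y(1^{\otimes i}\otimes Z\otimes1^{\otimes j})y'$ in which the entries of $y$ have column spin at most $i+1\leq k$. In the same way, the coefficients to the right of $Z$ in $\partial v_{k-1}(Z)$ have row spin at most $k-2$.

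In $\partial w_k(Z)$, project the entries of $y$ to column spin $k$ and apply $\tau$ to those of $y'$. We claim that the result is $w_k(1\otimes Z)p_k$. Only $i=k-1$ contributes. Then $y$ becomes $yp_k$, and $y'$ becomes a multiple of $p_k$. So we may first replace $1\otimes Z$ by $Z'=p_k(1\otimes Z)p_k$. Under $\Omega\mapsto\Omega Z'$, $\Omega^*\mapsto-Z'\Omega^*$, the inner terms in the derivative of an alternating product cancel in pairs. What remains is $w_kZ'$, as claimed.

Put $Y_k=U^*\xi_k$ and $Y=U^*\xi$. The entries of $Y_k$ are combinations of products $asb$, where $a,s,b$ are entries of $v_{k-1},S,w_k$. Thus $\partial Y_k$ has terms of two kinds:
\[asb_1\otimes b_2\qquad\text{and}\qquad a_1'\otimes a_2'sb .\]
Here $b_1$ has column spin at most $k$, and $a_2'$ has row spin at most $k-2$.

In $\tr_\cN(\partial Y\,\partial Y^*)$, a term of the first kind, with index $k$, must be paired with one of the second kind, with index $l$. The contribution contains the factor $\tau(b_1b^*)\tau(aa_2'^*)$. This vanishes unless $l\leq k$ and $k-1\leq l-2$, which is impossible. So $\tr_\cN L^2=0$ and
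\[J(\xi)=-\re\tr_\cN((\ad Y^*)\,\partial Y).\]
In this trace, right multiplication by $Y_l^*$ meets only terms of the second kind. They contribute zero, since they require $l=k$ and $l-1\leq k-2$. Left multiplication by $Y_l^*$ meets only terms of the first kind. It forces $l=k$, and it sees only $\tau(b_2)$ and the part of $b_1$ of column spin $k$.

By the claim and \eqref{wick}, $-J(\xi)$ therefore tends to $\sum a_k^2t_k$, where $t_k$ is the normalized trace of the map
\[M_n(\Cz)\ni Z\mapsto\frac n{d_k}\Tr_{k-1}(p_k(1\otimes Z)p_k).\]
This map is unital and positive, so $t_k\leq1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{volume}]
Define $f_\beta\in[0,1)$ by $\beta(1-f_\beta^2)=f_\beta$. We compare $f$ with $f_\beta$, first for $\beta\geq2$ and then for bounded $\beta$.

Take $a_k=\sqrt{1-r^2}(-r)^{k-1}$ with $0\leq r<1$. Lemmas \ref{wave} and \ref{jac} give
\[\frac{1-r^2}{1-f^2}-1+2\beta(r-f)\leq Cq^2\bigl(1+\beta(1-r)+\beta(1-f)\bigr).\]
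Letting $r\to1$ we get $\beta(1-f)\leq1$. For $\beta\geq2$ we may thus take $r=f+\theta(1-f)$ with $|\theta|\leq1/2$. The inequality then yields
\[2\theta\Bigl(\beta(1-f)-\frac f{1+f}\Bigr)\leq\frac{\theta^2}\beta+Cq^2 .\]
As a function of $f$, the bracket vanishes at $f_\beta$ and has derivative at most $-\beta$. The choices $\theta=\pm\min(1/2,q\sqrt\beta)$ give
\begin{equation}\label{cold}
\beta|f-f_\beta|\leq C(q\beta^{-1/2}+q^2)\qquad(\beta\geq2).
\end{equation}

Now let $\beta\leq\beta_0$, with $\beta_0$ fixed. By linearity, \eqref{first} also holds for $A=U^*\eta_k$, where $\eta_k=\Theta^kU$. The derivative of $\eta_k$ in the direction $\zeta=UZ$ satisfies
\[\dot\eta_k=\zeta U^*\eta_k+\eta_kU^*\zeta+\Theta\dot\eta_{k-1}.\]
So the numbers $c_k=\la U,\eta_k\ra$ satisfy
\begin{equation}\label{rec}
\beta(c_{k-1}-c_{k+1})=c_k+\epsilon_k\qquad(k\geq1).
\end{equation}
Here $\epsilon_k$ is a sum of terms $\tr_\cN(X\Theta^j)$, at most two for each $j=1,\dots,k$. In each term, $X$ is right multiplication by $U^*\eta$ or left multiplication by $\eta U^*$, for a covariant $\eta$ with $\|\eta\|_2=1$.

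We bound such a term in two ways. First, it equals $\la X^*\xi_1,\Theta^j\xi_1\ra$. By Lemma \ref{wave}, the unit vector $X^*\xi_1$ is orthogonal to $\xi_{j+1}$, and $\|\Theta^j\xi_1-\xi_{j+1}\|_2\leq Cjq$. So the term is $O(jq)$.

Second, it is $n^{-2}$ times a pairing of the entries of $\tau(U^{\otimes j})$ with the permuted entries of $\tau(U^{\otimes(j-1)}\otimes\eta)$ or $\tau(\eta\otimes U^{\otimes(j-1)})$, where $\tau$ is applied entrywise. These scalar matrices are supported on the invariant vectors, so they have rank at most $2^j$. They are contractions, since $\tau(\eta^*\eta)=\tau(\eta\eta^*)=1$ by \eqref{schur}. So the term is $O(2^jq^2)$.

Hence $|\epsilon_k|\leq C\min(k^2q,2^kq^2)$. Multiply \eqref{rec} by $(-f_\beta)^k$ and sum over $k$. Since $c_0=1$ and $|c_k|\leq1$, we get
\[\beta(c_1-f_\beta)=\sum_{k\geq1}(-f_\beta)^k\epsilon_k .\]
We have $f=\re c_1$, $f_\beta\leq\beta$ and $f_\beta\leq f_{\beta_0}<1$. By dominated convergence, $f-f_\beta=o(q)$ uniformly for $\beta\leq\beta_0$.

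Integrate this estimate and \eqref{cold} in $\beta$. The total error is $o(q)+O(q\beta_0^{-1/2}+q^2\log\beta)$, and $\beta_0$ is arbitrary. So, uniformly for $\beta\leq n^{400}$,
\[\Psi(\beta)=\int_0^\beta f_b\,db+o(1/n)=\tfrac12\log(1-f_\beta^2)+\beta f_\beta+o(1/n).\]
For (1), choose $\beta$ with $f_\beta=1-R^2/2$. For (2), take a maximizer at $\beta=n^{400}$ and use \eqref{cold}.
\end{proof}

\section{Stability of the relations}\label{stab}

\begin{proposition}\label{stable}
Let $\mu$ be an invariant law with error $\delta_0\leq n^{-25}$, $\delta_0\neq0$, and let $\cO$ be a neighbourhood of $\mu_0$. Then good microstates of $\mu$ lie within $2\delta_0^{1/10}$ of $\Gamma_N(\cO)$.
\end{proposition}

The proof takes up this section. We minimize a penalized error, reduce the resulting Hessian inequality to one for a $2\times2$ matrix of operators, and show that it forces the error to vanish.

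\subsection*{A minimizer}
Let $U_0$ have law $\mu$. Starting from $U=U_0$, allow finitely many moves $U\mapsto U\exp(U^*\xi-\xi^*U)$. Here $\xi$ is a covariant polynomial in $U_0$, $U$ and a new circular matrix. Let $\mathcal S$ be the closure of the resulting set of joint laws of $(U_0,U)$. It is compact, consists of invariant laws, and is stable under the moves.

Choose a point of $\mathcal S$ minimizing $\delta(U)^{1/5}+\|U-U_0\|_2^2$. Then $\delta=\delta(U)\leq\delta_0$ and $\|U-U_0\|_2\leq\delta_0^{1/10}$. It suffices to prove that $\delta=0$. In that case $U$ has law $\mu_0$, and we can carry out an approximating finite sequence of moves on microstates, with Ginibre matrices in place of the circular ones.

Suppose that $\delta>0$, and put $\lambda=10\,\delta^{9/5}\geq\delta^2$. The first variation shows that $\frac15\delta^{-9/5}U^tU+U_0^*U$ is self-adjoint. The second variation and \eqref{hess} show that $Q(\xi)\geq-\lambda\|\xi\|_2^2$ for covariant polynomials $\xi$ that are linear in $S$.

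The form $Q$ is given by a self-adjoint element of ${\rm End}(M_n)\otimes B\otimes B^{\rm op}$, for which $S$ is a trace vector. Polynomials in this element, applied to $S$, are covariant. We conclude that
\begin{equation}\label{crit}
\|U^*D-W\|\leq\lambda,\qquad Q\geq-\lambda\ \text{ on }M_n(L^2(B)\otimes\mathcal Y),
\end{equation}
where $\mathcal Y$ is the right $B$-module $\ell^2\otimes L^2(B)$.

\subsection*{Reduction to a $2\times2$ matrix}
Let $\cM_{l,k}$ be the Hilbert space of matrices $y=p_lyp_k$ with entries in $\mathcal Y$. For $Y\in M_n(B)$, the formula $(y\cdot Y)_{I,Jb}=\sum_ay_{Ia,J}Y_{ab}$ and the isometries $T$ define operators
\begin{equation}\label{face}
\mathsf Y\colon\cM_{l+1,k}\oplus\cM_{l-1,k}\longrightarrow\cM_{l,k-1}\oplus\cM_{l,k+1}.
\end{equation}
Together they form a $2\times2$ matrix of operators on $\bigoplus\cM_{l,k}$. Inside an ultrapower of this sum, let $\cH$ be the closed span of the sequences on whose supports $\min(l,k)\to\infty$. Let $\cH_i\subset\cH$ be the part supported on $k-l=i$. The matrix $\sU$ is unitary on $\cH^2$. By \eqref{frob} and $d_{k-1}/d_k\to q$, the matrices attached to $U$, $\bar U$ and $D$ are
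\[\sU=\begin{pmatrix}\sa&\sbb\\\scc&\sd\end{pmatrix},\qquad\begin{pmatrix}\sd^*&q\scc^*\\q^{-1}\sbb^*&\sa^*\end{pmatrix},\qquad\sD=\begin{pmatrix}-\sg^*&\sh\\-q^{-1}\sh^*&\sg\end{pmatrix},\]
where $\sg=\sd-\sa^*$ and $\sh=\sbb-q\scc^*$. The equation $\sD=0$ is the defining relation of $SU_{-q}(2)$, in accordance with the monoidal equivalence of \cite{BDV}.

Put $\sW=\re(\sU^*\sD)$ and $\sW'=\sU\sW\sU^*$. They are right multiplication by $W'$ on the last row index and by $W$ on the last column index, respectively. By \eqref{crit}, $\|\sU^*\sD-\sW\|\leq\lambda$. Let $\nu=\|x\|^{1/2}\leq2$. Since $\|\sD(0,y)\|^2\leq q\|y\otimes D\|^2\leq qn\nu^2\|y\|^2$, we have $\|\sg\|,\|\sh\|\leq2\nu$.

For $y=(s,e,o,o')\in\cH_0\oplus\cH_0\oplus\cH_2\oplus\cH_{-2}$, define
\begin{align*}
K(y)&=\|(e,o)-\sU(s,o)\|^2+\|(o',e)-\sU^*(o',s)\|^2,\\
Q_0(y)&=K(y)-\la(e,o),\sW'(e,o)\ra-\la(o',s),\sW'(o',s)\ra .
\end{align*}

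\begin{lemma}\label{reduce}
$Q_0(y)\geq-C\lambda\|y\|^2$.
\end{lemma}

\begin{proof}
Let $y^t$ be matrices on $H_t\otimes\Cz^n$ with entries in $\mathcal Y$. Let $s,e,o,o'$ be the sums over $t$ of their blocks in $\cM_{t+1,t+1}$, $\cM_{t-1,t-1}$, $\cM_{t-1,t+1}$, $\cM_{t+1,t-1}$. Let $v^t$ be $v_t$ with its legs reversed, and put
\[\xi_{ab}=\sum_t(-1)^t\sqrt{nd_t}\sum_{I,J}v^t_{IJ}\otimes y^t_{Ia,Jb}.\]
By \eqref{schur}, $\|\xi\|_2=\|y\|$, and $\la\xi,\xi W\ra$ is the sum of the two $\sW'$ terms. The entries of $W'$ have column spin zero and $v^t$ is unitary. Averaging over the column coaction therefore gives $\la\xi,W'\xi\ra=\tr(W)\|y\|^2$. Finally, by \eqref{schur} and \eqref{frob},
\[\la\xi,\Theta\xi\ra=-\sum_t\sum_{l=t\pm1}\gamma_t^l(v)\,\bigl\la T_l^{t*}y^l,\,(y^tT_t^l)\cdot U\bigr\ra .\]
By Lemma \ref{words} and \eqref{crit}, all $\gamma_t^l(v)$ are $1+O(\lambda)$. With $1$ in their place, the sum is $\la(e,o),\sU(s,o)\ra+\la(o',s),\sU(o',e)\ra$. Thus $Q(\xi)=Q_0(y)+O(\lambda)\|y\|^2$, and the inequality \eqref{crit} passes to $\cH$.
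\end{proof}

We record some identities. Unitarity of $\sU$ gives
\begin{gather}
\scc^*\sd=-q\sa^*\scc^*-\sa^*\sh,\qquad\scc\sd=-q\sd\scc-\sd\sh^*+\scc\sg,\label{i1}\\
\sW_{22}-q^2\sW'_{22}=\tfrac12(\sg^*\sg+\sh^*\sh+\sh\sh^*-q^2\sg\sg^*)+q\re(\scc\sh+\sh\scc).\label{i2}
\end{gather}
Indeed, both sides of \eqref{i2} equal $1-\re(\sa\sd)-q^2(1-\re(\sd\sa))$. Comparing the off-diagonal entries of $\sU^*\sD$ gives
\begin{equation}\label{i3}
\begin{aligned}
\sh\sd&=-q(\sg\sbb+\sa^*\sh+\scc^*\sg)+O(\lambda),\\
\sbb\sd&=-q(\sd\sbb+\sa^*\sh+\scc^*\sg)+O(\lambda).
\end{aligned}
\end{equation}
Each identity has a \emph{mirror image} under $(\sa,\sbb,\scc,\sd)\mapsto(\sd^*,\sbb^*,\scc^*,\sa^*)$.

We test $Q_0$ on the following vectors. Given $s\in\cH_0$ with $\|s\|\leq2$, put
\begin{align*}
(e_1,o_1)&=\sU(s,0),&(e_{t+1},o_{t+1})&=\sU(0,o_t),\\
(o'_1,e'_1)&=\sU^*(0,s),&(o'_{t+1},e'_{t+1})&=\sU^*(o'_t,0).
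\end{align*}
For $1/2\leq r<1$, let $e=\sum_{t\geq1}r^te_t$, and define $o,e',o'$ likewise. Set $y(s)=(s,e,o,o')$. Then $(e,o)=r\sU(s,o)$ and $(o',e')=r\sU^*(o',s)$. From $\sum_t\sd^t\scc\scc^*\sd^{*t}\leq1$ and its mirror image we get
\begin{equation}\label{kin}
\|y(s)\|^2\leq\frac C{1-r},\qquad K(y(s))\leq C(1-r)+2\|e-e'\|^2 .
\end{equation}
Put $\rho_t=\|\sg o_t\|+\|\sh o_t\|+\|\sh^*o_t\|\leq C\nu$, and define $\rho_t'$ from $o_t'$ in the same way. We have $\scc^*\scc-\scc\scc^*=\sd\sd^*-\sa^*\sa=O(\nu)$. Together with \eqref{i3}, this shows that $\Delta_t=\|e_t-e'_t\|$ satisfies
\begin{equation}\label{mis}
\begin{gathered}
\Delta_1=\|\sg^*s\|,\qquad\Delta_2\leq Cq\nu+\|\sh\scc s\|+\|\sh^*\scc^*s\|,\\
\Delta_{t+1}\leq q\Delta_t+Cq(\nu\|e_t\|+\rho_{t-1}+\rho'_{t-1})+C\lambda\qquad(t\geq2).
\end{gathered}
\end{equation}

\subsection*{The error is small in operator norm}

\begin{lemma}\label{sup}
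$\nu\leq Cn\sqrt\lambda$.
\end{lemma}

\begin{proof}
We may assume that $\nu\geq\sqrt\lambda$, so that $\lambda\leq q^2\nu$. Let $\zeta\in L^2(B)$ be the normalized spectral projection of $x$ for $[\nu^2/2,\nu^2]$. Consider the unit vectors of $\cM_{k,k}$ whose entries, in an orthonormal basis of $H_k$, are $d_k^{-1}\epsilon_{IJ}\otimes\zeta$ with $\epsilon_{IJ}\in\ell^2$ orthonormal. Let $s_0\in\cH_0$ be their class as $k\to\infty$. After summing over the other indices, the Gram matrix of the $\ell^2$ factors in the last $i$ row indices and the last $j$ column indices is $p_i/d_i\otimes p_j/d_j$. It follows that
\begin{gather*}
\|\sD(s_0,0)\|^2=\|\sD^*(0,s_0)\|^2=\la\zeta,\zeta x\ra\in[\nu^2/2,\nu^2],\qquad\|\sg^*s_0\|\leq q\nu,\\
\|\sD(\scc s_0,0)\|^2\leq d_2^{-1}\sum\|\zeta U_{ab}D_{a'b'}\|^2\leq2\nu^2 .
\end{gather*}
Also $\|\sD^*(0,\scc s_0)\|\leq\|\sD^*\sU(s_0,0)\|+\|\sD^*(\sa s_0,0)\|\leq C\nu$. These bounds and their mirror images show that $s=s_0$ satisfies
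\begin{equation}\label{seed}
\|\sg^*s\|\leq Cq\nu,\qquad\|\sh z\|+\|\sh^*z\|\leq Cq\nu\quad\text{for }z=s,\ \scc s,\ \scc^*s .
\end{equation}

Let $\sV=\sW_{11}+\sW'_{22}$, so that $\|\sV\|\leq C\nu/q$. By \eqref{x}, $\la s_0,\sV s_0\ra\geq0$ and $\la\sW_{11}s_0,\sW'_{22}s_0\ra=\frac14\|\zeta x\|^2\geq0$. Bounding the row Gram matrix $p_k/d_k$ by $(p_{k-1}\otimes1)/d_k$, and using $d_{k-2}/d_k\leq q^2$, we get $\|\sW_{21}s_0\|\leq q\|\sW(s_0,0)\|$. Hence $\|\sV s_0\|\geq\nu/2$. Put
\[s=s_0+\kappa q\,\sV s_0/\|\sV s_0\|,\]
with a small absolute constant $\kappa>0$. Then \eqref{seed} still holds, and $\la s,\sV s\ra\geq\kappa q\nu/2$.

We evaluate $Q_0$ on $y(s)$. Different values of $t$ belong to different summands \eqref{face}. So $\|e-e'\|^2=\sum r^{2t}\Delta_t^2$, and
\begin{equation}\label{pot}
K(y(s))-Q_0(y(s))=\la s,\sV s\ra+O(1-r)+\sum_{t\geq1}r^{2t}(r^2\pi_t+\pi'_t),
\end{equation}
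where $\pi_t=\la o_t,\sW_{22}o_t\ra$ and $\pi_t'=\la o'_t,\sW'_{11}o'_t\ra$. Put $R=\sum r^{2t}\rho_t^2$ and $R'=\sum r^{2t}\rho_t'^2$.

Let $\sigma_t=\|\scc o_t\|+\|\scc^*o_t\|$. By \eqref{i1} and $\sbb=q\scc^*+\sh$, both $\sigma_{t+1}$ and $\|e_{t+1}\|$ are at most $q\sigma_t+\rho_t$. So both are at most $4q^t+\sigma'_t$, for a sequence with $\sum r^{2t}\sigma_t'^2\leq CR$. With \eqref{mis} and \eqref{seed}, this gives
\begin{equation}\label{kin2}
\|e-e'\|^2\leq Cq^2(\nu+R+R')+C\lambda/(1-r).
\end{equation}

By \eqref{i2},
\[\pi_t\geq\tfrac16\rho_t^2-q\sigma_t(\|\sh o_t\|+\|\sh^*o_t\|)+q^2P_t,\qquad P_t=\la o_t,\sW'_{22}o_t\ra-\tfrac12\|\sg^*o_t\|^2 .\]
The operators $\sW'$ and $\sD^*$ send $(e_t,0)$ to vectors of norm at most $C\nu\|e_t\|$. They send $(e_t,o_t)$ to vectors of norm at most $C\nu$ if $t=1$, and at most $\rho_{t-1}+C\lambda$ if $t\geq2$. Thus $P_1\geq-C\nu$, and for $t\geq2$
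\[P_t\geq\pi_{t-1}-C\bigl(\|e_t\|\rho_{t-1}+\nu\|e_t\|^2+\rho_{t-1}^2+\lambda\bigr).\]
Now sum over $t$ with weights $r^{2t}$, using \eqref{seed} for $t=1$. We get
\[(1-q^2r^2)\sum r^{2t}\pi_t\geq(\tfrac16-Cq)R-Cq^2\nu-C\lambda/(1-r).\]
The mirror image of this inequality holds for $\pi_t'$ and $R'$.

For large $n$, the positive multiples of $R$ and $R'$ absorb those in \eqref{kin2}. So \eqref{kin}, \eqref{pot} and Lemma \ref{reduce} give
\[\kappa q\nu/2\leq Cq^2\nu+C(1-r)+C\lambda/(1-r).\]
Take $1-r=\sqrt\lambda$.
\end{proof}

\subsection*{The error vanishes}
By Lemma \ref{sup}, $\nu$ and $\|\sD\|$ are at most $\omega=Cn^2\sqrt\lambda$. Note that $\delta\leq\omega$ and $\lambda\leq\omega^2\leq q\delta$.

View $d_k^{-1/2}w_k$ as a unit vector of $\cM_{k-2,k}$, by moving its first two row indices into $\ell^2$. Let $\psi\in\cH_2$ be the class of the normalized sums of these vectors over $j\leq k<2j$, as $j\to\infty$. By Lemma \ref{words},
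\[\re\la\psi,\sd\psi\ra\geq1-2q^2\delta^2,\qquad\re\la\psi,\sa\psi\ra=1-(\tfrac12+O(q))\delta^2 .\]
Since $\sU$ is unitary, this means that
\begin{equation}\label{psi}
\|\sU^{\pm1}(0,\psi)-(0,\psi)\|\leq2q\delta,\qquad\|\sU^{\pm1}(\psi,0)-(\psi,0)\|=(1+O(q))\delta .
\end{equation}
In particular $\sg\psi$, $\sh\psi$ and $\sh^*\psi$ are $O(\delta)$. The mirror image of the first identity in \eqref{i3}, applied to $\psi$, improves this to $\sh^*\psi=O(q\delta)$. Hence $\sbb^*\psi=O(q\delta)$, and \eqref{psi} yields $\|\sg\psi\|\geq\delta/2$.

Put $(z_1,z_2)=\sW(0,\psi)$. Its norm lies between $\delta/3$ and $C\delta$. By \eqref{psi}, $\sW'_{22}\psi=\scc z_1+\sd z_2+O(\omega^2)$. So \eqref{i2} gives
\[z_2=q^2\sd z_2+\scc z+\scc^*z'+O(\omega^2),\qquad\text{with }\|z\|,\|z'\|\leq Cq\delta .\]
By \eqref{i1}, $\|\sd^{*t}\scc\|$ and $\|\sd^{*t}\scc^*\|$ are at most $q^t+C\omega$. Also $\sd^*\sd=1-q\scc\sbb+O(\omega)$. Thus $\|z_2\|\leq Cq\delta$, and
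\[\|\sd^{*t}z_2\|\leq q^2\|\sd^{*(t-1)}z_2\|+Cq^{t+1}\delta+C\omega^2\qquad(t\geq1).\]
With $1-r=\sqrt\omega$, we obtain
\begin{equation}\label{z}
\|z_1\|\geq\delta/4,\qquad\sum_{t\geq0}r^t\|\sd^{*t}z_2\|\leq Cq\delta+C\omega^{3/2}.
\end{equation}

We apply the Cauchy--Schwarz inequality for the non-negative form $Q_1=Q_0+C\lambda\|\cdot\|^2$ to two vectors. The first is $y_0=(0,\sbb\psi,\psi,0)$. By \eqref{psi}, $K(y_0)\leq C\delta^2$. Since
\[\la\psi,\sW_{22}\psi\ra=1-\re\la\sd\psi,\sa^*\psi\ra-q\re\la\sbb\psi,\scc^*\psi\ra\geq-C\delta^2,\]
we also get $Q_1(y_0)\leq C\lambda$.

The second vector is $y(s)$, with $s=z_1/\|z_1\|\in\cH_0$. By \eqref{mis}, $\Delta_t\leq C\omega$ for all $t$. So \eqref{kin} gives $\|y(s)\|\leq C\omega^{-1/4}$, and both $K(y(s))$ and $Q_1(y(s))$ are at most $C\sqrt\omega$. It follows that
\[|\la(e,o),\sW'(\sbb\psi,\psi)\ra|\leq C\lambda^{1/2}\omega^{1/4}.\]
Here $(e,o)=r\sU(s,o)$ and $(\sbb\psi,\psi)=\sU(0,\psi)+O(\delta)$. So the inner product equals $r\|z_1\|+r\la o,z_2\ra+O(\omega^{3/2})$, where $o=\sum r^t\sd^{t-1}\scc s$. By \eqref{z}, for large $n$,
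\[\delta\leq C\lambda^{1/2}\omega^{1/4}+C\omega^{3/2}\leq Cn^3\delta^{9/8}.\]
This contradicts $0<\delta\leq n^{-25}$, and Proposition \ref{stable} is proved. \qed

\section{Linearization and $1$-bounded entropy}\label{ent}

It remains to study a neighbourhood of one microstate. For this we need the spectral measure of $\Theta$, which was analysed in \cite{BV}. A short computation gives it in closed form.

\begin{lemma}\label{spec}
For $U=u$, the spectral measure $\sigma$ of $\Theta$ with respect to $\tr_\cN$ satisfies
\[n^2\sigma=\delta_1+\delta_{-1}+(n^2-2-2\cos2\theta)\frac{d\theta}{2\pi}.\]
The element $\sum u_{ij}\otimes u_{ij}^{\rm op}$ is semicircular on $[-2,2]$.
\end{lemma}

\begin{proof}
The matrix $P=\mu_0(u^{\otimes j})$ is the projection onto the span of the non-crossing pairings of $j$ points. It is real and invariant under reversing the legs. So the $j$-th moment of $\sum u_{ij}\otimes u_{ij}^{\rm op}$ is $\Tr P$, the number of such pairings.

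From $\Theta^jS=\{u^{\otimes j},u^{\otimes j}\}$ we get $n^2\tr_\cN\Theta^j=\Tr(P\varrho^2)$, where $\varrho$ rotates the legs. This counts the non-crossing pairings fixed by $\varrho^2$. Each of them contains a pair of neighbours, and is determined by that pair. So the count is $0$ for odd $j$, $1$ for $j=2$, and $2$ for even $j\geq4$.
\end{proof}

Consequently, for $0<\eta,r<1$,
\begin{equation}\label{det}
\sigma\{|1+z|\leq\eta\}\leq n^{-2}+\eta,\qquad\Bigl|\int\log|1+rz|\,d\sigma\Bigr|\leq\frac2{n^2}\log\frac1{1-r}.
\end{equation}
Let $V$ be a good microstate of $\mu_0$, and let $\Theta$ be the corresponding operator on $M_m(\Cz)$. Its spectral measure is close to $\sigma$. For $A\in\mathfrak u(m)$ we have
\[\mathcal LA:=VA-\overline{VA}=(1+\Theta^{-1})VA .\]
The operator $\Theta+\Theta^{-1}$ preserves the real form $V\mathfrak u(m)$ of $M_m(\Cz)$. So \eqref{det} also controls dimensions and determinants on $\mathfrak u(m)$.

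We normalize Lebesgue measure on $\mathfrak u(m)$ to agree with Haar measure at the origin. For the unnormalized trace metric, $U(m)$ has volume $(2\pi)^{m(m+1)/2}/\prod_{k<m}k!$. Hence
\begin{equation}\label{ball}
m^{-2}\log{\rm vol}\{\|A\|_2\leq R\}\longrightarrow\log R-\tfrac14 .
\end{equation}

\begin{lemma}\label{cover}
Let $0<\eps\leq n^{-16}$. The following holds for good microstates $V$ of $\mu_0$.
\begin{enumerate}
\item The unitaries with $\|U-V\|_2\leq\eps$ and $\delta(U)\leq\eps^2$ are covered by $\exp(C\eps^{1/4}m^2)$ sets of orbital diameter less than $\eps/2$.
\item If $\eps=n^{-16}$ and $n^{-201}\leq\delta\leq n^{-199}$, the unitaries with $\|U-V\|_2\leq\eps$ and $\delta(U)\leq\delta$ have Haar measure at most $\exp(m^2(\log\delta-\frac14)+CN^2\log n)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $R\leq\eps$, and let $U'$ be a unitary with $\|U'-V\|_2\leq\eps$. Write $y\equiv y'$ if $y-y'$ is within $C\sqrt\eps R$ of a matrix of rank at most $C\eps m$ and $2$-norm at most $CR$. If $\|y\|\leq C$, $\|y\|_2\leq C\eps$ and $\|z\|_2\leq CR$, then $yz\equiv0\equiv zy$; to see this, cut the singular values of $y$ at $\sqrt\eps$. The low rank matrices in question have a $\sqrt\eps R$-net of size $\exp(C\eps\log(1/\eps)m^2)$.

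If $\|U-U'\|_2\leq R$, write $U=U'e^A$ with $\|A\|_2\leq2R$. Then $U-U'\equiv VA$. So there is a set of matrices $y$ of the above size, depending on $U'$, such that
\begin{equation}\label{lin}
\|\mathcal LA-y\|_2\leq\delta(U)+C\sqrt\eps R
\end{equation}
for one of them. Put $\eta=\eps^{1/4}$, and let $F\subset\mathfrak u(m)$ be the spectral subspace of $\mathcal L^*\mathcal L$ for $[0,\eta^2]$. By \eqref{det}, $\dim F\leq N^2+2\eta m^2$. If $\delta(U)\leq\eta R/100$, then $y$ determines the component of $A$ orthogonal to $F$ up to $R/25$.

(2) As long as $\delta\leq\eta R/100$, the part of our set in a ball of radius $R$ is therefore covered by $e^{CN^2}$ balls of radius $R/2$ centred in the set. After $C\log n$ halvings we reach $R\leq100\delta/\eta$. With $1-r=\eta n^{-2}$, \eqref{lin} then gives
\[\|(1+r\Theta^{-1})VA-y\|_2\leq\delta(1+Cn^{-2}).\]
The volume of this ellipsoid is bounded by \eqref{det} and \eqref{ball}, and the exponential map does not increase volume.

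(1) Take $U'=V$ and $R=\eps$. For $a\in\mathfrak u(N)$ put $\nabla a=V^*aV-a$, so that $\mathcal L\nabla a=[a,V-\bar V]$. By Lemma \ref{spec}, the limiting spectral measure of $\nabla^*\nabla$ is supported in $[1,3]$. The normalized Hilbert--Schmidt norm of $\mathcal L\nabla$ is at most $2\delta(V)$. So on a subspace $\mathfrak g\subset\mathfrak u(N)$ of dimension at least $N^2-\eta m^2$, we have $\|\nabla a\|_2\geq\|a\|_2/2$ and $\|\mathcal L\nabla a\|_2\leq\eps\|a\|_2$.

Thus $\nabla\mathfrak g$ makes an angle $O(\eps/\eta)$ with a subspace of $F$ of codimension at most $3\eta m^2$. We can therefore write $A=\nabla a+A_0+A_1$, where $\|a\|_2\leq C\eps$, $\|A_1\|_2\leq\eps/10$, and $A_0$ lies in a fixed set of size $\exp(C\eta m^2)$. Finally $e^{-a}Ue^a\equiv V+VA_0+VA_1$. The choice of $A_0$ and of a point of the net thus locates the orbit of $U$ within $\eps/5$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
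Fix $\eps=n^{-16}$ and write $h=h(A_o(n)'')$.

For the lower bound, let $\mu$ be the law in Proposition \ref{volume}(2), with error $\delta$. Let $\cO$ be a small neighbourhood of $\mu_0$. Good microstates of $\mu$ have error at most $\delta(1+n^{-2})$. By Proposition \ref{stable}, they lie within $\eps/3$ of $\Gamma_N(\cO)$. An orbit is covered by $(C/\eps)^{N^2}$ balls of radius $\eps/3$. So the good microstates of $\mu$ are covered by $K_{\eps/3}(C/\eps)^{N^2}$ sets of the kind in Lemma \ref{cover}(2). Therefore
\[n^2\log\delta-o(n)\leq n^2\chi(\mu)\leq h+n^2(\log\delta-\tfrac14)+C\log n,\]
that is, $h\geq n^2/4-o(n)$.

For the upper bound, apply Lemma \ref{cover}(1) at the scales $2^{-j}\eps$. This gives $h\leq h_\eps+Cn^2\eps^{1/4}\leq h_\eps+1$. The set $\Gamma_N(\cO)$ contains $K_\eps$ points at mutual distance at least $\eps$. For each such point $V$, and a Ginibre matrix $S$, put
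\[\xi=\frac R{\sqrt2}(1+r\Theta)^{-1}S,\qquad A=V^*\xi-\xi^*V,\qquad U=Ve^A,\]
with $R=n^{-20}$ and $r=1-n^{-2}$.

Then $VA$ is a Gaussian vector in $V\mathfrak u(m)$ with covariance $R^2m^{-2}|1+r\Theta|^{-2}$. Each $\Theta^kS$ is again Ginibre, so $\|A\|\leq Cn^2R$ with probability at least $9/10$. Since $r|1+z|^2\leq|1+rz|^2$ on the unit circle, the following hold together with probability at least $1/2$:
\[\|A\|\leq Cn^2R<\eps/2,\qquad\delta(U)\leq R(1+Cn^{-2}),\]
and the law of $U$ is as close as we like to the law $\mu$ obtained by the same formulas from $u$ and a free circular matrix.

The law $\mu$ is invariant. The sets of unitaries coming from different points $V$ are disjoint. On each of them the exponential map is injective, with Jacobian at least $(1-Cn^4R^2)^{m^2}$. Among sets of Gaussian probability $1/2$, an ellipsoid has the least volume. So \eqref{det}, \eqref{ball} and Proposition \ref{volume}(1) give
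\[h_\eps+n^2(\log R-\tfrac14)-C\log n\leq n^2\chi(\mu)\leq n^2\log R+o(n).\]
Hence $h\leq n^2/4+o(n)$.
\end{proof}

\end{document}
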